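\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[]{A decomposition of the blowup solutions to the focusing, mass-critical NLS with arbitrary mass in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimensions $d\ge7$, every finite energy solution to the focusing, mass-critical nonlinear Schr\"odinger equation that blows up in finite time is, at all times near the blowup time, the sum of a fixed function, a bounded number of rescaled bound states, and an error that tends to zero in $L^2$. No symmetry and no bound on the mass are assumed. Global solutions with finite variance have a similar decomposition.
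\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the equation
\begin{equation}\label{nls}
iu_t+\Delta u+|u|^pu=0,\qquad p=\tfrac4d,\qquad u(0)=u_0\in H^1(\R^d).
\end{equation}
It has a unique maximal solution $u\in C([0,T);H^1)$, see \cite{Caz}, and $u$ is said to blow up in finite time if $T<\infty$. The flow conserves
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac1{2+p}\int|u|^{2+p},
\]
and the symmetry $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ leaves $M$ unchanged.

Let $Q$ be the positive radial solution of $\Delta Q+Q^{1+p}=Q$. By \cite{Wei},
\begin{equation}\label{gn}
E(f)\ge\tfrac12\big(1-(M(f)/M(Q))^{2/d}\big)\|\nabla f\|_{L^2}^2 .
\end{equation}
A function $f\neq0$ with $M(f)\le M(Q)$ and $E(f)\le0$ equals $Q$ up to scaling, translation and phase.

Solutions with mass below $M(Q)$ scatter \cite{D15}. At mass $M(Q)$, the non-scattering solutions are the soliton $e^{it}Q$ and its pseudoconformal transformation, up to symmetries. This is due to Merle \cite{Mer} for finite time blowup in $H^1$, and to Dodson \cite{D1,D2} for $L^2$ data when $d\le15$.

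Above $M(Q)$, the soliton resolution conjecture predicts that a blowup solution splits into a regular part and finitely many concentrating solitary waves. Merle and Rapha\"el \cite{MR} proved this for mass slightly above $M(Q)$, assuming a spectral property. Several bubbles may concentrate at one point \cite{MaR}. For large mass, Nawa \cite{Na} extracted finitely many global, zero energy profiles at the smallest scale, along a particular sequence of times. His remainder need not be small in $L^2$. Kwak and Kwon \cite{KK} excluded blowup at the self-similar rate, and for radial solutions they excluded any bubble at the scale $\sqrt{T-t}$. Recently, Zhang determined the limit of the mass density.

\begin{theorem}\label{tZ}
Suppose $u$ solves \eqref{nls} and $T<\infty$. There exist $u^*\in L^2$, a nonempty finite set $S=\{a_i\}\subset\R^d$, and $m_i\ge M(Q)$ such that, as $t\nearrow T$,
\[
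u(t)\rightharpoonup u^*\ \text{ in }L^2,\qquad |u(t)|^2dx\rightharpoonup|u^*|^2dx+\sum m_i\delta_{a_i}.
\]
The second limit holds against all bounded continuous functions.
\end{theorem}
\begin{proof}
This is part of \cite[Theorem 1.2]{Z}.
\end{proof}

Theorem \ref{tZ} does not say what the mass $m_i$ consists of. Part of it could be spread thinly over an unbounded number of scales, or could be carried by waves of much higher frequency than the bubbles. We show that in high dimensions all of it is carried by finitely many solutions that never disperse.

\begin{definition}
A bound state is a bounded, weakly continuous function $U:\R\to L^2(\R^d)$ that solves \eqref{nls} in the sense of distributions and satisfies
\[
U(s)\in H^1\ \text{ for every }s\in\R,\qquad\sup_{s\in\R}\int|x|^2|U(s,x)|^2dx<\infty .
\]
\end{definition}

Solitary waves $e^{i\omega s}\varphi(x)$, $\omega>0$, are bound states. Every bound state is an ordinary $H^1$ solution on an open dense set of times, see Lemma \ref{lBaire}.

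\begin{theorem}\label{tmain}
Let $d\ge7$, and suppose $u$ solves \eqref{nls} with $T<\infty$. Every sequence $t_n\nearrow T$ has a subsequence along which
\begin{equation}\label{dec}
\Big\|u(t_n)-u^*-\sum_{j=1}^J\lambda_{j,n}^{-d/2}\,U_j\Big(0,\frac{x-x_{j,n}}{\lambda_{j,n}}\Big)\Big\|_{L^2}\to0 .
\end{equation}
Here $1\le J\le J_0(d,M(u))$, the $U_j$ are bound states with $U_j(0)\ne0$, and the following hold.
\begin{enumerate}
\item $\lambda_{j,n}=o(\sqrt{T-t_n})$. If $j\ne k$, then either $|\log(\lambda_{j,n}/\lambda_{k,n})|\to\infty$, or $\lambda_{j,n}=\lambda_{k,n}$ and $|x_{j,n}-x_{k,n}|/\lambda_{j,n}\to\infty$.
\item Each $x_{j,n}$ converges to a point of $S$, and $m_i=\sum_{j:\,x_{j,n}\to a_i}M(U_j(0))$.
\item For each $k$, $\sum_{j:\,\lambda_{j,n}=\lambda_{k,n}}E(U_j(0))\le0$. In particular, each scale contains a bubble of mass at least $M(Q)$.
\end{enumerate}
\end{theorem}

The sequence $t_n$ is arbitrary. Hence the $L^2$ distance from $u(t)-u^*$ to the sums of at most $J_0$ rescaled and translated bound states tends to zero as $t\nearrow T$.

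\begin{corollary}\label{cor}
If every $m_i$ equals $M(Q)$, then every $U_j(0)$ equals $Q$ up to symmetries. If $u$ is radial, then $J\le\sum m_i/M(Q)$.
\end{corollary}
\begin{proof}
In the first case (2) and \eqref{gn} give $E(U_j(0))\ge0$, so (3) forces $E(U_j(0))=0$. In the radial case $|x_{j,n}|\lesssim\lambda_{j,n}$, since otherwise the rotated copies of the bubble would have unbounded total mass. So each scale contains one bubble, and (3) applies.
\end{proof}

Global solutions decompose in the same way.

\begin{theorem}\label{tglob}
Let $d\ge7$, $u_0\in H^1$, $xu_0\in L^2$, and $T=\infty$. There exists $u_+\in L^2$ such that every sequence $t_n\to\infty$ has a subsequence along which
\[
u(t_n)=e^{it_n\Delta}u_++\sum_{j=1}^Je^{i\gamma_{j,n}}e^{i\frac{x\cdot x_{j,n}}{2t_n}}\lambda_{j,n}^{-d/2}\,U_j\Big(0,\frac{x-x_{j,n}}{\lambda_{j,n}}\Big)+o_{L^2}(1).
\]
Here $0\le J\le J_0(d,M(u))$, the $U_j$ are bound states, $\gamma_{j,n}\in\R$, $\lambda_{j,n}=o(\sqrt{t_n})$, and $x_{j,n}/t_n$ converges.
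\end{theorem}

\begin{remark}
We do not prove that bound states are solitary waves. When $d\ge7$, the two theorems reduce soliton resolution, at all times and for every mass, to this Liouville statement. It is the only missing step for $H^1$ blowup solutions and for global solutions with finite variance.
\end{remark}

Decompositions into radiation and compact pieces go back to Tao \cite{T1}, who treated global solutions that are bounded in $H^1$, for mass-supercritical powers. Here no such bound is available, and the scales of the bubbles are not controlled.

The main new estimate is a Harnack inequality for a localized variance, Theorem \ref{tH}, whose error term is superlinear. It comes from a virial weight that differs from $|x|^2$ by $|x|^\beta$ near each bubble. Hardy's inequality makes this weight coercive when $\beta<d$, and the error is superlinear when $\beta>6$. This is the source of the restriction $d\ge7$, which is also the condition for the static tail $|x|^{2-d}$ to have finite variance.

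Several ingredients come from earlier work. Localized virial identities are used in \cite{OT}, and rapidly growing virial weights in high dimensions in \cite{T2}. The use of Strichartz estimates where the weight degenerates is a variant of \cite[Proposition 2.3]{Z}. The induction on scales follows the bubble trees of harmonic map theory \cite{Pa}. Section \ref{sself} combines the pseudoconformal symmetry with a Carleman inequality of \cite{IK}, as in \cite{KK}.

\section{Reductions of a blowup solution}
Until Section \ref{sglob}, $d\ge7$ and $u$ is as in Theorem \ref{tmain}. Write $M=M(u)$, $E=E(u)$, $2^*=\frac{2d}{d-2}$, and $\rho(t,\Omega)=\int_\Omega|u(t)|^2$. Implicit constants may depend on $d$ and $M$. The small constant $\eta=\eta(d)$ is fixed in Section \ref{sconc}, and $\eta_1=\eta_1(d,M)\ll\eta$ is fixed in Section \ref{sneck}.

Given a finite set $X\subset\R^d$ and $0<R\le\Lambda$, put
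\[
D(x)=\dist(x,X),\qquad\ell=\min(D,\Lambda),\qquad N(t,R)=R^{-2}\int_{D\le R}D^2|u(t)|^2 .
\]
If $X$ is empty then $D=\infty$ and $N=0$. We will use the condition
\begin{equation}\label{small}
\rho\big(t,B(y,\ell(y)/2)\big)\le\eta\qquad\text{whenever }\ell(y)\ge R/4 .
\end{equation}
The first step is to locate the mass that concentrates below a given scale.

\begin{lemma}\label{latoms}
Let $t_n\nearrow T$ and $0<\lambda_n\to0$. After passing to a subsequence, there exist a finite, possibly empty, set $X_n=\{x_n^\alpha\}$, numbers $\mu_\alpha\ge\eta/4$, a constant $\delta_1\in(0,1)$, and radii $0<r_n=o(\lambda_n)$ with the following properties, for $\Lambda_n=\delta_1\lambda_n$ and $n$ large.
\begin{enumerate}
\item[(a)] $X_n$ is $10\Lambda_n$-separated, and $\lim_{\delta\to0}\limsup_n|\rho(t_n,B(x_n^\alpha,\delta\lambda_n))-\mu_\alpha|=0$.
\item[(b)] If $r_n\le R\le\Lambda_n$, then \eqref{small} holds at time $t_n$ and $N(t_n,R)\lesssim\eta_1$.
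\item[(c)] If $X_n\neq\emptyset$, there is an $\alpha$ such that balls of radius $o(r_n)$ centered in $B(x_n^\alpha,\Lambda_n/2)$ have mass at most $\mu_\alpha-\eta_1$ at time $t_n$.
\end{enumerate}
\end{lemma}
The points $x_n^\alpha$ will be called the atoms at scale $\lambda_n$. By (a), $\sum\mu_\alpha\le M$.

\begin{proof}
Passing to subsequences, choose a maximal family of sequences $y_n^i$ with $\rho(t_n,B(y_n^i,\lambda_n))\ge\eta/4$ and $|y_n^i-y_n^j|/\lambda_n\to\infty$ for $i\ne j$. The family is finite. For some $K$ and all large $n$, every ball of radius $\lambda_n$ centered outside $\bigcup B(y_n^i,K\lambda_n)$ has mass less than $\eta/4$.

Take vague limits of the measures $|u(t_n)|^2dx$, centered at $y_n^i$ and rescaled by $\lambda_n$. Their point masses of size at least $\eta/4$ define $x_n^\alpha$ and $\mu_\alpha$. All other point masses are smaller than $\eta/4$. Therefore, for $\delta_1$ small and $n$ large, the $x_n^\alpha$ are $11\Lambda_n$-separated,
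\[
\rho(t_n,B(x_n^\alpha,2\Lambda_n))\le\mu_\alpha+\eta_1,\qquad\rho\Big(t_n,B\setminus\bigcup B(x_n^\alpha,\Lambda_n/2)\Big)\le\eta/2
\]
for every ball $B$ of radius $\Lambda_n$.

Let $r_n^\alpha$ be the least radius of a ball with center in $\overline{B}(x_n^\alpha,\Lambda_n)$ and mass at least $\mu_\alpha-\eta_1$. Then $r_n^\alpha=o(\lambda_n)$. The center of this ball is within $o(\lambda_n)$ of $x_n^\alpha$, because $2\mu_\alpha-\eta_1>\mu_\alpha+\eta_1$. Move $x_n^\alpha$ to that center. The annulus $r_n^\alpha\le|x-x_n^\alpha|\le\Lambda_n$ then has mass at most $2\eta_1$.

Set $r_n=\eta_1^{-1/2}\max_\alpha r_n^\alpha$, or take any $r_n=o(\lambda_n)$ if there are no atoms. Since there are at most $4M/\eta$ atoms, (a) and (b) follow. Property (c) holds for an index that attains the maximum along a subsequence.
\end{proof}

Theorem \ref{tmain} will be reduced to four statements. In the first two, $t_n$ and $\lambda_n$ are as in Lemma \ref{latoms} and satisfy $\lambda_n^2\le C(T-t_n)$ for some $C$.

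\begin{theorem}\label{tscale}
Suppose $\lambda_n^{d/2}u(t_n,y_n+\lambda_nx)\rightharpoonup\varphi$ in $L^2$, and that each $(x_n^\alpha-y_n)/\lambda_n$ either converges or tends to infinity. Let $\mathcal A$ be the set of finite limits. Then $\varphi\in H^1$, and the convergence is strong in $L^2_{loc}(\R^d\setminus\mathcal A)$.
\end{theorem}

\begin{theorem}\label{tneck}
With $D=\dist(\cdot,X_n)$,
\begin{equation}\label{noneck}
\lim_{K\to\infty}\limsup_n\rho\big(t_n,\{Kr_n\le D\le\lambda_n/K\}\big)=0 .
\end{equation}
Moreover, there is a constant $C'$ such that for all $s\in\R$ and $K>0$,
\begin{equation}\label{var}
\limsup_n\ r_n^{-2}\int_{D\le Kr_n}D^2|u(t_n+r_n^2s)|^2\le C' .
\end{equation}
\end{theorem}

\begin{theorem}\label{tself}
We have
\begin{equation}\label{par}
\lim_{K\to\infty}\limsup_{t\nearrow T}\|u(t)-u^*\|_{L^2(\dist(x,S)\ge K\sqrt{T-t})}=0 .
\end{equation}
Moreover, $(T-t)^{d/4}u(t,a_i+\sqrt{T-t}\,x)\rightharpoonup0$ for each $i$.
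\end{theorem}

Given $t_n\nearrow T$, call $(\lambda_n,Y_n,g_n)$ a \emph{stage} if the following hold:
\begin{itemize}
\item $\lambda_n^2\le T-t_n$, and $Y_n=\{y_n^i\}$ is a finite family with $|y_n^i-y_n^j|/\lambda_n\to\infty$ for $i\ne j$;
\item $g_n$ is a finite sum of fixed $L^2$ functions, translated and rescaled in $L^2$ to scales $\gg\lambda_n$;
\item the function $g_n$ approximates $u(t_n)$ away from $Y_n$, that is,
\begin{equation}\label{stage}
\lim_{K\to\infty}\limsup_n\|u(t_n)-g_n\|_{L^2(\dist(x,Y_n)\ge K\lambda_n)}=0 .
\end{equation}
\end{itemize}
The mass of $g_n$ in balls of radius $O(\lambda_n)$ tends to zero uniformly. So the atoms at scale $\lambda_n$ lie within $O(\lambda_n)$ of $Y_n$. The \emph{profiles} of the stage are the weak limits $\varphi_i$ of $\lambda_n^{d/2}u(t_n,y_n^i+\lambda_nx)$, along a subsequence.

\begin{theorem}\label{tenergy}
The profiles of a stage satisfy $\sum_iE(\varphi_i)\le0$.
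\end{theorem}

\begin{proof}[Proof that Theorems \ref{tscale}--\ref{tenergy} imply Theorem \ref{tmain}]
By Theorem \ref{tself}, $(\sqrt{T-t_n},S,u^*)$ is a stage whose profiles vanish. Given any stage, apply Lemma \ref{latoms} at scale $\lambda_n$ and put
\[
g_n'=g_n+\sum_i\lambda_n^{-d/2}\varphi_i\Big(\frac{x-y_n^i}{\lambda_n}\Big).
\]
By \eqref{stage} and Theorem \ref{tscale}, $\|u(t_n)-g_n'\|_{L^2(D\ge\delta\lambda_n)}\to0$ for every $\delta>0$. If there are no atoms, then $u(t_n)-g_n'\to0$ in $L^2$ and we stop. Otherwise \eqref{noneck} shows that $(r_n,X_n,g_n')$ is a new stage.

The atoms of the new stage lie within $O(r_n)$ of $X_n$. Those near $x_n^\alpha$ have total mass at most $\mu_\alpha$. By (c), for one $\alpha$ each of them has mass at most $\mu_\alpha-\eta_1$. Thus $\sum\mu_\alpha^2$ decreases by at least $\eta\eta_1/4$. The process stops after $O(1)$ stages, each with $O(1)$ profiles. Discarding the zero profiles gives \eqref{dec} and (1). Then (2) follows from Theorem \ref{tZ} and orthogonality, and (3) follows from Theorem \ref{tenergy} and \eqref{gn}.

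It remains to extend each profile to a bound state. Consider a stage other than the first, so that $\lambda_n^2=o(T-t_n)$, and set
\[
u_n(s,x)=\lambda_n^{d/2}u(t_n+\lambda_n^2s,y_n^i+\lambda_nx).
\]
The nonlinearity is bounded in $L^{2d/(d+4)}\subset H^{-2}$, so
\begin{equation}\label{lip}
\|u_n(s)-u_n(s')\|_{H^{-2}}\lesssim|s-s'| .
\end{equation}
Along a subsequence, $u_n(s)\rightharpoonup U(s)$ for every $s\in\R$, with $U$ weakly continuous and $U(0)=\varphi_i$.

Apply Theorem \ref{tscale} at the times $t_n+\lambda_n^2s$. It shows that $U(s)\in H^1$, and that every subsequence of $u_n(s)$ has a further subsequence converging almost everywhere. Since $\frac{2d}{d+4}>1$, it follows that $|u_n|^pu_n(s)\rightharpoonup|U|^pU(s)$. Hence $U$ solves \eqref{nls}. Finally, \eqref{var} for the preceding stage gives $\int|x|^2|U(s)|^2\le C'$ for all $s$.
\end{proof}

\section{A coercive weight}
Fix $\beta=\frac{13}2$, so that $6<\beta<d$.

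\begin{lemma}\label{lweight}
There is a radial function $\psi=r^2\chi(r)$, smooth for $r>0$, with the following properties. The function $\chi$ is strictly increasing on $(0,1]$, equals $1$ for $r\ge1$, and equals $c_\psi r^{\beta-2}$ near $0$. Also $|\nabla^j\psi|\lesssim r^{2-j}\chi$ for $j\le4$, and $\nabla^2\psi\gtrsim\chi I$. Finally, for $v\in H^1$ vanishing near the origin,
\begin{equation}\label{coer}
\int4\nabla^2\psi(\nabla v,\nabla\bar v)-\Delta^2\psi\,|v|^2\ \gtrsim\ \int\chi\,\big(|\nabla v|^2+r^{-2}|v|^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $b_0$ be smooth and nonincreasing, with $b_0=\beta$ on $(-\infty,-1]$, $b_0>2$ on $(-\infty,0)$, and $b_0=2$ on $[0,\infty)$. For $\varepsilon$ small put
\[
\psi(r)=\exp\int_0^{\log r}b_0(\varepsilon y)\,dy,\qquad b=b_0(\varepsilon\log r).
\]
Then $\psi'=b\psi/r$, $\psi''=(b(b-1)+O(\varepsilon))\psi/r^2$, and
\[
\Delta^2\psi=\big(b(b-2)(b+d-2)(b+d-4)+O(\varepsilon)\big)\psi/r^4 .
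\]
This gives all the claims except \eqref{coer}.

Let $g=4b(b-1)\psi/r^2$. Expanding $\int g\,|\partial_rv+\frac{b+d-4}{2r}v|^2\ge0$ and integrating by parts,
\[
\int g|\partial_rv|^2\ge\int\big(b(b-1)(b+d-4)^2-O(\varepsilon)\big)\frac\psi{r^4}|v|^2 .
\]
Now observe that
\[
b(b-1)(b+d-4)^2-b(b-2)(b+d-2)(b+d-4)=b(b+d-4)(d-b)\ge1 .
\]
So, for $\varepsilon$ small, a fraction strictly less than one of the radial term dominates $\Delta^2\psi|v|^2$, with a multiple of $\psi r^{-4}|v|^2$ to spare. The angular derivatives have coefficient $4b\chi$. This proves \eqref{coer}.
\end{proof}

\section{Almost concavity of the variance}\label{sconc}
Let $X$ be $10\Lambda$-separated, $0<R\le\Lambda$, and $\Lambda^2|E|\le1$. The last condition holds in every application, since $\Lambda\to0$. Put
\[
\K(t)=\int_{D\ge R/16}|\nabla u(t)|^2+\ell^{-2}|u(t)|^2 .
\]

\begin{theorem}\label{tH}
There exist $\eta(d)>0$ and $\kappa_0,c_0>0$, depending on $d$ and $M$, with the following property. Let $I=[t_0-\tau,t_0+\tau]\subset[0,T)$ and $0<\kappa\le\kappa_0$. Suppose that \eqref{small} holds at time $t_0$, and that
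\begin{equation}\label{hyp}
N(t_0,R)\le\kappa,\qquad\frac{\tau^2}{R^4}\Big(\kappa^{5/4}+\frac{R^2}{\Lambda^2}\Big)\le c_0\kappa .
\end{equation}
Then
\begin{equation}\label{concl}
\sup_{t\in I}N(t,R/2)\lesssim\kappa,\qquad\int_I(\tau-|t-t_0|)\,\K(t)\,dt\lesssim\kappa R^2,
\end{equation}
and \eqref{boot} below holds on $I$.
\end{theorem}

We use the virial identities. If $\zeta$ is real, with bounded derivatives of order at most four, then $m_\zeta(t)=\int\zeta|u(t)|^2$ satisfies
\begin{equation}\label{vir}
m_\zeta'=2\,\mathrm{Im}\int\bar u\,\nabla\zeta\cdot\nabla u,\qquad m_\zeta''=\int4\nabla^2\zeta(\nabla u,\nabla\bar u)-\Delta^2\zeta|u|^2-\tfrac4{d+2}\Delta\zeta|u|^{2+p}.
\end{equation}
Also, on a ball $B$ of radius $r$, H\"older's and Sobolev's inequalities give
\begin{equation}\label{sob}
\int_B|f|^{2+p}\lesssim_d\|f\|_{L^2(B)}^p\int_B|\nabla f|^2+r^{-2}|f|^2 .
\end{equation}

Nothing is known about $u$ very close to $X$, so there the weight has to equal $D^2$ exactly. Let $A=A(d)$ be large and put
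\[
h=AR\sqrt\kappa,\qquad w=(h/R)^{\beta-2}.
\]
For $\kappa_0$ small we have $h\ll R$. Choose $f$ with $f=0$ on $[0,1]$, $f=(s-1)^8$ just to the right of $1$, $f=s^\beta$ for $s\ge2$, and $f$ smooth with $f''>0$ on $(1,\infty)$. This is possible because $\beta>2$. Define
\[
\Phi=\begin{cases}D^2-c_\psi wh^2f(D/h),&D\le2h,\\ D^2(1-\chi(D/R)),&D\ge2h,\end{cases}
\qquad
W=\begin{cases}w\,(D/h-1)_+^7,&D\le2h,\\ \chi(D/R),&D>2h,\end{cases}
\]
with $\Phi=0$ and $W=1$ if $X$ is empty. Then $\Phi\in C^4$ is supported in $\{D\le R\}$, $0\le\Phi\le D^2$, and $\Phi\gtrsim D^2$ on $\{D\le R/2\}$. Moreover $2I-\nabla^2\Phi\gtrsim WI$. Put
\[
V(t)=\int\Phi|u(t)|^2,\qquad\K_W[v]=\int W\big(|\nabla v|^2+\ell^{-2}|v|^2\big),
\]
and note that $\K\lesssim\K_W[u]$.

The bootstrap hypothesis is
\begin{equation}\label{boot}
\rho(t,\{h\le D\le R/2\})\le4\eta,\qquad\rho\big(t,B(y,\ell(y)/4)\big)\le4\eta\ \text{ whenever }\ell(y)\ge R/4 .
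\end{equation}
Under \eqref{boot}, every ball $B(y,\ell(y)/4)$ with $D(y)\ge4h$ has mass at most $4\eta$. Since $\ell$ is $1$-Lipschitz, any subset of $\{D\ge4h\}$ can be covered with bounded overlap by such balls centered in it. So \eqref{sob} gives $\int_{D\ge R/8}|u|^{2+p}\lesssim\K$. Therefore, by \eqref{vir},
\begin{equation}\label{second}
|m_\zeta''|\lesssim\big\||\nabla^2\zeta|+\ell^2|\Delta^2\zeta|\big\|_{L^\infty}\,\K\qquad\text{if }\nabla\zeta\text{ is supported in }\{D\ge R/8\}.
\end{equation}

\begin{lemma}\label{lvir}
Suppose \eqref{boot} holds for $|t-t_0|\le\sigma$, and put $\omega(t)=(\sigma-|t-t_0|)_+$. Let $v=\theta u$, where $\theta(x)$ is Lipschitz, $0\le\theta\le1$, and $\theta=1$ on $\{D\le R\}$. If $\eta(d)$ is small, then
\begin{multline*}
V(t_0+\sigma)+V(t_0-\sigma)+c\int\omega\,\K_W[v]\,dt\\
\le2V(t_0)+\int\omega\Big(16E(v)+\frac C{\Lambda^2}\int_{D\ge\Lambda}|v|^2\Big)dt+Cw\Big(\sigma+\frac{\sigma^2}{h^2}\Big).
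\end{multline*}
\end{lemma}
\begin{proof}
Since $v=u$ on the support of $\Phi$, \eqref{vir} gives $V''=16E(v)-H(v)+P(v)$, where
\[
H(v)=\int4(2I-\nabla^2\Phi)(\nabla v,\nabla\bar v)+\Delta^2\Phi|v|^2,\qquad P(v)=\tfrac4{d+2}\int(2d-\Delta\Phi)|v|^{2+p}.
\]

\noindent\textbf{Step 1: the quadratic term.} Choose $\theta_0^2+\sum_{a\in X}\theta_a^2=1$, where $\theta_a$ is supported in $2h\le|x-a|\le2\Lambda$ and equals $1$ on $4h\le|x-a|\le\Lambda$. We may take the gradients to be $O(1/h)$ and $O(1/\Lambda)$ on the inner and outer transition zones. Then $H(v)=H(\theta_0v)+\sum H(\theta_av)$, up to an error bounded by a constant times
\[
\mathcal E=wh^{-2}+\Lambda^{-2}\int_{D\ge\Lambda}|v|^2 .
\]
To $H(\theta_av)$ apply \eqref{coer}, rescaled by $R$. For $H(\theta_0v)$ use $2I-\nabla^2\Phi\gtrsim WI$. On the support of $\theta_0$, the integral of $(|\Delta^2\Phi|+W\ell^{-2})|v|^2$ is $O(\mathcal E)$. Hence
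\begin{equation}\label{Hlow}
H(v)\ge3c\,\K_W[v]-C\mathcal E,\qquad c=c(d)>0 .
\end{equation}

\noindent\textbf{Step 2: the nonlinear term on $D\ge4h$.} Here $2d-\Delta\Phi\lesssim W$, and $W$ is comparable to a constant on each ball $B(y,\ell(y)/4)$. By \eqref{sob}, this part of $P(v)$ is at most $C_d\eta^{p/2}\K_W[v]\le c\,\K_W[v]$.

\smallskip
\noindent\textbf{Step 3: the nonlinear term on $D\le4h$.} Here $2d-\Delta\Phi\lesssim w(D/h-1)_+^6$, which is not bounded by $W$. For $k\ge0$, let $\zeta_k$ equal $1$ where $2^{-k}\le D/h-1\le2^{2-k}$, and be supported where $2^{-k-1}\le D/h-1\le2^{3-k}$. Choose it with $|\nabla^j\zeta_k|\lesssim(2^k/h)^j$. Then
\[
(i\partial_t+\Delta)(\zeta_ku)=-|u|^p\zeta_ku+[\Delta,\zeta_k]u,\qquad\|[\Delta,\zeta_k]u\|_{L^2}\lesssim2^kh^{-1}K_k^{1/2}+4^kh^{-2},
\]
where $K_k=\int_{\operatorname{supp}\zeta_k}|\nabla u|^2$.

By \eqref{boot}, $|u|^p$ has $L^{d/2}$ norm $O(\eta^{p/2})$ on the support of $\zeta_k$. So the endpoint Strichartz estimate \cite{KT} absorbs the term $|u|^p\zeta_ku$. It gives $\|\zeta_ku\|_{L^2_tL^{2^*}_x}\lesssim1$ on any interval where $\|[\Delta,\zeta_k]u\|_{L^1_tL^2_x}\le1$. Partitioning into such intervals, for any $I'\subset[t_0-\sigma,t_0+\sigma]$ we get
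\[
\int_{I'}\!\int\zeta_k^2|u|^{2+p}\lesssim\int_{I'}\|\zeta_ku\|_{L^{2^*}}^2\lesssim1+\int_{I'}\big(2^kh^{-1}K_k^{1/2}+4^kh^{-2}\big).
\]
Take $I'=[t_0-\sigma',t_0+\sigma']$ and integrate over $0\le\sigma'\le\sigma$. Then multiply by $w2^{-6k}$ and sum in $k$. Observe that
\[
2^{-5k}h^{-1}K_k^{1/2}\le\varepsilon2^{-7k}K_k+\varepsilon^{-1}2^{-3k}h^{-2},\qquad w\sum2^{-7k}K_k\lesssim\K_W[v].
\]
For $\varepsilon$ small, this part of $\int\omega P(v)\,dt$ is therefore at most $c\int\omega\K_W[v]\,dt+Cw(\sigma+\sigma^2h^{-2})$.

The lemma follows from these three steps and $\int\omega V''=V(t_0+\sigma)+V(t_0-\sigma)-2V(t_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tH}]
At time $t_0$, \eqref{boot} holds with $\eta$ in place of $4\eta$, provided $A^{-2}\le\eta$. Suppose that \eqref{boot} holds for $|t-t_0|\le\sigma\le\tau$. Apply Lemma \ref{lvir} with $\theta=1$. We have $V(t_0)\le\kappa R^2$, $\sigma\le h^2+\sigma^2h^{-2}$, and
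\[
wh^2=A^{13/2}\kappa^{13/4}R^2,\qquad wh^{-2}=A^{5/2}\kappa^{5/4}R^{-2}.
\]
So by \eqref{hyp}, for $\kappa_0$ and $c_0$ small depending on $A$,
\begin{equation}\label{key}
V(t_0+\sigma)+V(t_0-\sigma)+c\int\omega\,\K_W[u]\,dt\le4\kappa R^2 .
\end{equation}
All terms on the left are nonnegative. Thus
\[
\rho(t_0\pm\sigma,\{h\le D\le R/2\})\le C_d\,\kappa R^2h^{-2}=C_dA^{-2}\le\eta
\]
for $A$ large.

Next let $\ell(y)\ge R/4$. Let $\zeta$ be a bump function that equals $1$ on $B(y,\ell(y)/4)$ and is supported in $B(y,\ell(y)/2)$. Since $m_\zeta\ge0$, \eqref{small}, \eqref{second} and \eqref{key} give
\[
m_\zeta(t_0\pm\sigma)\le2m_\zeta(t_0)+\int\omega|m_\zeta''|\,dt\le2\eta+C\kappa\le3\eta .
\]
So \eqref{boot} improves to $3\eta$. Since $u\in C_tL^2_x$, it holds on all of $I$. Then \eqref{key} implies \eqref{concl}.
\end{proof}

\section{Decay of the mass in a neck}\label{sneck}
Because the error in \eqref{hyp} is superlinear in $\kappa$, Theorem \ref{tH} can be applied on intervals much longer than $R^2$. This gives a gain at each scale.

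\begin{proof}[Proof of Theorem \ref{tneck}]
Write $N(R)=N(t_n,R)$, $\Lambda=\Lambda_n$, and $\nu(R)=\rho(t_n,\{R/2\le D\le R\})$. Then
\begin{equation}\label{rec}
N(R)\le\tfrac14N(R/2)+\nu(R),\qquad\nu(R)\le4N(R).
\end{equation}
Let $r_n\le R\le\Lambda$ and $L\ge2$. Set $\tau=LR^2$ and $\kappa=N(R)+2c_0^{-1}L^2R^2\Lambda^{-2}$. By Lemma \ref{latoms}(b), Theorem \ref{tH} applies at $t_0=t_n$ provided
\begin{equation}\label{Lcond}
\kappa\le\kappa_0,\qquad L^2\kappa^{1/4}\le c_0/2,\qquad LR^2<T-t_n .
\end{equation}
It gives $\int_{|t-t_n|\le R^2}\K\lesssim\kappa/L$.

Let $\zeta$ equal $1$ on $\{R/2\le D\le R\}$ and be supported in $\{R/4\le D\le2R\}$. Then $m_\zeta\lesssim R^2\K$, and $|m_\zeta'|\lesssim\K$ by \eqref{vir}. Hence $m_\zeta(t_n)\lesssim\int_{|t-t_n|\le R^2}\K$. That is,
\begin{equation}\label{gain}
\nu(R)\le C_1\big(L^{-1}N(R)+LR^2\Lambda^{-2}\big),
\end{equation}
where $C_1$ does not depend on $\eta_1$.

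First take $L=\max(2,10C_1)$. Since $N(R)\lesssim\eta_1$, we can now fix $\eta_1$ so small that \eqref{Lcond} holds for $r_n\le R\le\delta_2\Lambda$, with some $\delta_2>0$ independent of $n$. We also require that Lemma \ref{latoms}(b) give $N\le\kappa_0$. By \eqref{rec} and \eqref{gain},
\[
N(R)\le\tfrac5{18}N(R/2)+CR^2\Lambda^{-2}.
\]
Since $\frac5{18}<2^{-3/2}$, iteration gives
\begin{equation}\label{decay}
N(R)\lesssim(r_n/R)^{3/2}+R^2\Lambda^{-2},\qquad r_n\le R\le\delta_2\Lambda .
\end{equation}
Summing $\nu(R)\le4N(R)$ over dyadic $R$ proves \eqref{noneck}.

Next let $N_j=\limsup_nN(2^jr_n)$, so that $N_j\lesssim2^{-3j/2}$. Take $R=2^jr_n$ and $L=2^{j/8}$. Then $L^2\kappa^{1/4}\lesssim2^{-j/8}+o(1)$ as $n\to\infty$, so \eqref{Lcond} holds for $j\ge j_0$ and $n$ large. Therefore
\[
N_j\le\tfrac14N_{j-1}+C_12^{-j/8}N_j .
\]
Since $\sum2^{-j/8}<\infty$, this implies $N_j<C_24^{-j}$ for all $j$, for some constant $C_2$.

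Finally fix $s$. Apply Theorem \ref{tH} with $R=2^jr_n$, $\kappa=C_24^{-j}$, and $\tau=|s|r_n^2$. Condition \eqref{hyp} holds when $j$ is large depending on $s$, and $n$ is large. The first bound in \eqref{concl} is then \eqref{var} with $K=2^{j-1}$, and its constant does not depend on $j$ or $s$. The left side of \eqref{var} is increasing in $K$, so the proof is complete.
\end{proof}

\begin{corollary}\label{ckin}
Let $L\ge1$ and $R=\delta\Lambda_n$, where $\delta>0$ is sufficiently small. For $n$ large, $N(t_n,R)\lesssim\delta^2$, and Theorem \ref{tH} applies with $t_0=t_n$, $\tau=2LR^2$ and $\kappa=CL^2\delta^2$. Consequently
\[
\frac1{LR^2}\int_{|t-t_n|\le LR^2}\K(t)\,dt\lesssim\Lambda_n^{-2}.
\]
The constants do not depend on $L$ or $\delta$.
\end{corollary}
\begin{proof}
The bound on $N$ follows from \eqref{decay}. Then \eqref{hyp} holds for $C$ large and $\delta$ small, and the last bound follows from \eqref{concl}.
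\end{proof}

\section{Compactness at a fixed scale}
\begin{proof}[Proof of Theorem \ref{tscale}]
Let $u_n(s,x)=\lambda_n^{d/2}u(t_n+\lambda_n^2s,y_n+\lambda_nx)$, and measure lengths in these variables. Constants may now depend on $\delta_1$. By Corollary \ref{ckin} with $L=1$, for every small $R$ and $n$ large,
\begin{equation}\label{avg}
R^{-2}\int_{|s|\le R^2}\int_{D\ge R/16}|\nabla u_n|^2\lesssim1 .
\end{equation}

Let $\zeta\in C_c^\infty(\R^d\setminus\mathcal A)$ be real, and take $R$ smaller than the distance from its support to $\mathcal A$. Then $v_n=\zeta u_n$ is bounded in $L^2_sH^1$ on $|s|\le R^2$. Since $|u_n|^p$ is bounded in $L^\infty_sL^{d/2}$, the equation shows that $\partial_sv_n$ is bounded in $L^2_sH^{-1}$.

By the Aubin--Lions lemma, a subsequence converges in $L^2_{s,x}$ to some $v\in L^2_sH^1\cap H^1_sH^{-1}\subset C_sL^2$, and $v_n(s)\rightharpoonup v(s)$ for every $s$. By \eqref{vir} and \eqref{avg}, the functions $\|v_n(s)\|_{L^2}^2$ are equicontinuous. They converge to $\|v(s)\|_{L^2}^2$ in $L^1_s$, and hence at every $s$. Therefore $v_n(0)\to\zeta\varphi$ strongly.

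Next, by \eqref{avg} there are times $|s_n|\le R^2$ with $\int_{D\ge R/16}|\nabla u_n(s_n)|^2\lesssim1$. Let $\varphi_R$ be a weak limit point of $u_n(s_n)$. Then $\|\nabla\varphi_R\|_{L^2(\dist(x,\mathcal A)>R)}\lesssim1$, and $\|\varphi_R-\varphi\|_{H^{-2}}\lesssim R^2$ by \eqref{lip}. Letting $R\to0$ gives $\varphi\in H^1(\R^d\setminus\mathcal A)$. A finite set has zero capacity, so $\varphi\in H^1(\R^d)$.
\end{proof}

\begin{lemma}\label{lBaire}
Let $U$ be a bounded, weakly continuous $L^2$ valued solution of \eqref{nls} on an interval, with $U(s)\in H^1$ for every $s$. Then $U$ is an ordinary $H^1$ solution on an open dense set of times.
\end{lemma}
\begin{proof}
The sets $\{s:\|\nabla U(s)\|_{L^2}\le k\}$ are closed and cover the interval. By Baire's theorem, every subinterval contains an interval on which $U\in L^\infty H^1$. Solutions in this class are unique, see \cite[Chapter 4]{Caz}.
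\end{proof}

\section{No bubbles at the self-similar scale}\label{sself}
This section proves Theorem \ref{tself}. The first step is to bound the flux of mass up to time $T$.

\begin{lemma}\label{lflux}
Suppose the hypotheses of Theorem \ref{tH} hold with $R=\Lambda$, $\kappa=\kappa_0$, and every $\tau<T-t_0$. Suppose that $r\ge R$, and that the annulus $r/2\le|x-a_i|\le r$ lies in $\{D\ge R\}$. Then $\rho(t_0,B(a_i,r))\ge m_i-CR/r$.
\end{lemma}
\begin{proof}
Let $\zeta$ be a bump function that equals $1$ on $B(a_i,r/2)$ and is supported in $B(a_i,r)$. By \eqref{vir} and \eqref{second}, $|m_\zeta'|\lesssim r^{-1}\K^{1/2}$ and $|m_\zeta''|\lesssim r^{-2}\K$. By \eqref{concl}, there is a time $t'\in[t_0-\tau/2,t_0]$ with $\K(t')\lesssim R^2\tau^{-2}$. Hence
\[
|m_\zeta(t_0+\tau)-m_\zeta(t_0)|\lesssim\tau|m_\zeta'(t')|+\int_I(\tau-|t-t_0|)|m_\zeta''|\,dt\lesssim\frac Rr .
\]
Let $\tau\nearrow T-t_0$ and use Theorem \ref{tZ}.
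\end{proof}

\begin{proof}[Proof of \eqref{par}]
Let $t_n\nearrow T$ and $\sqrt{T-t_n}\ll\varrho_n\to0$. Apply Lemma \ref{latoms} at a scale with $\sqrt{T-t_n}\ll\lambda_n\ll\varrho_n$, and take $R=\Lambda_n$. There are $O(1)$ atoms. So one of the radii $r=8^{-k}\varrho_n$, $0\le k\le\#X_n$, satisfies the hypothesis of Lemma \ref{lflux}. Thus $\rho(t_n,B(a_i,\varrho_n))\ge m_i-o(1)$. Since the sequences were arbitrary,
\[
\lim_{K\to\infty}\liminf_{t\nearrow T}\rho\big(t,B(a_i,K\sqrt{T-t})\big)\ge m_i .
\]
In the limit, the mass outside these balls is therefore at most $M-\sum m_i=\|u^*\|_{L^2}^2$. For fixed $K$, the restriction of $u(t)$ to the exterior of the balls converges weakly to $u^*$. This proves \eqref{par}.
\end{proof}

The second claim of Theorem \ref{tself} uses two results of Ionescu and Kenig, \cite[Theorems 2.1 and 2.5]{IK}. See also \cite[Section 2]{KK}.

\begin{theorem}\label{tIK}
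\textup{(1)} Let $\phi$ be smooth, with $\phi(0)=0$, $\phi'$ nonincreasing, $\phi'=1$ on $(-\infty,1]$, and $\phi'=0$ on $[2,\infty)$. Put $G=e^{kL\phi(y_1/L)}$, where $k\ge0$ and $L\ge L_0(k)$. If $z\in C([\sigma_1,\sigma_2];L^2)$, $\sigma_2-\sigma_1\le1$, and $(i\partial_\sigma+\Delta)z=f_1+f_2$ with $f_1\in L^1L^2$ and $f_2\in L^2L^{\frac{2d}{d+2}}$, then
\[
\|Gz\|_{L^\infty L^2\cap L^2L^{2^*}}\lesssim_d\|Gf_1\|_{L^1L^2}+\|Gf_2\|_{L^2L^{\frac{2d}{d+2}}}+\|Gz(\sigma_1)\|_{L^2}+\|Gz(\sigma_2)\|_{L^2}.
\]
\textup{(2)} An $H^1$ solution of \eqref{nls} that is supported in the same half-space at two different times is zero.
\end{theorem}

\begin{proof}[Proof of the second claim of Theorem \ref{tself}]
Let $t_n\nearrow T$ and $\lambda_n^2=T-t_n$. As in Section 2, along a subsequence
\[
\lambda_n^{d/2}u(T+\lambda_n^2s,a_i+\lambda_nx)\rightharpoonup U(s)\qquad\text{for all }s<0 .
\]
By Theorem \ref{tscale}, $U$ is a weakly continuous solution of \eqref{nls} with $U(s)\in H^1$ for every $s$. It suffices to prove that $U=0$.

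By \eqref{par}, there is a constant $K_0$ such that, for $t_0$ near $T$, the hypotheses of Theorem \ref{tH} hold with $X=S$, $R=\Lambda=K_0\sqrt{T-t_0}$, $\kappa=\kappa_0$, and every $\tau<T-t_0$. Balls that shrink to $a_i$ have mass at most $m_i+o(1)$. So Lemma \ref{lflux} and \eqref{concl} imply, for all $s<0$ and $r>0$,
\begin{equation}\label{Ubd}
\int_{|x|\ge r}|U(s)|^2\lesssim\frac{\sqrt{|s|}}r,\qquad\int_{3s/2}^{s/2}\int_{|x|\ge K_0\sqrt{|s|}}|\nabla U|^2\lesssim1,
\end{equation}
with constants depending on $K_0$.

Make the pseudoconformal transformation
\[
\tilde U(\sigma,y)=\sigma^{-d/2}e^{i|y|^2/4\sigma}\,U(s,y/\sigma),\qquad\sigma=\frac1{1+|s|}\in(0,1).
\]
Let $b\ge K_0$ be large. The half-space $y_1\ge b$ corresponds to $\Omega_s=\{x_1\ge b(1+|s|)\}$, on which $|x|\ge2b\sqrt{|s|}$. By \eqref{Ubd}, the mass of $\tilde U(\sigma)$ in this half-space is $O(\sqrt{|s|}/(b(1+|s|)))$. This is $O(1/b)$, and it tends to zero as $\sigma\to0$ and as $\sigma\to1$.

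Let $\zeta(y_1)$ be smooth, with $\zeta=0$ for $y_1\le b$ and $\zeta=1$ for $y_1\ge b+1$. Put $z=\zeta\tilde U$, so that
\[
(i\partial_\sigma+\Delta)z=[\Delta,\zeta]\tilde U-|\tilde U|^pz .
\]
By \eqref{Ubd}, the function $\zeta(x_1/(1+|s|))U$ lies in $L^2H^1\cap H^1H^{-1}$ locally in time. Hence $z\in CL^2\cap L^2L^{2^*}$ on compact subintervals of $(0,1)$. Since $d\sigma=\sigma^2ds$, a dyadic decomposition in $|s|$ and \eqref{Ubd} give
\[
\|[\Delta,\zeta]\tilde U\|_{L^1L^2}\lesssim_b\int_{-\infty}^0\frac{\|\nabla U(s)\|_{L^2(\Omega_s)}+\|U(s)\|_{L^2(\Omega_s)}}{1+|s|}\,ds<\infty .
\]

Apply Theorem \ref{tIK}(1) on $[\sigma_1,\sigma_2]\subset(0,1)$, with $L\ge b+2$. The weight $G$ is bounded, and $|\tilde U|^p$ is small in $L^\infty L^{d/2}$ on $y_1\ge b$. So the term $|\tilde U|^pz$ can be absorbed. Letting $\sigma_1\to0$ and $\sigma_2\to1$ removes the boundary terms, and leaves
\[
e^{k(b+2)}\sup_\sigma\|\tilde U(\sigma)\|_{L^2(y_1\ge b+2)}\lesssim_be^{k(b+1)} .
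\]
Let $k\to\infty$. It follows that $U(s)$ is supported in $x_1\le(b+2)(1+|s|)$. By Lemma \ref{lBaire} and Theorem \ref{tIK}(2), $U$ vanishes on a dense set of times. By weak continuity, $U=0$.
\end{proof}

\section{The energy of the bubbles}
The energy of $u$ is negligible at the scale of a bubble. To prove Theorem \ref{tenergy}, we show that neither the atoms nor the exterior region can supply negative energy.

\begin{proof}[Proof of Theorem \ref{tenergy}]
Rescale so that $\lambda_n=1$. The energy of $u$ then tends to zero, and constants may depend on $\Lambda=\delta_1$. Fix $r$ small and $K$ large. Choose smooth functions with $\theta_0^2+\theta_1^2+\theta_2^2=1$ as follows:
\begin{itemize}
\item $\theta_0=1$ on $\{D\le r\}$ and $\theta_0=0$ on $\{D\ge2r\}$;
\item $\theta_2=0$ where $\dist(x,Y_n)\le K$ and $\theta_2=1$ where $\dist(x,Y_n)\ge2K$.
\end{itemize}
Let $Z$ be the union of the transition zones, on which the gradients are $O(1/r)$ and $O(1/K)$ respectively. Then
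\begin{equation}\label{split}
E(u)\ge\sum_{k=0}^2E(\theta_ku)-C\int_Z\Big(\sum_k|\nabla\theta_k|^2|u|^2+|u|^{2+p}\Big).
\end{equation}

Take $L$ large, $R\ll r$, and $\sigma=LR^2$. Let $\langle\cdot\rangle$ denote the time average with density $\sigma^{-2}(\sigma-|t-t_n|)_+$. Below, $o(1)$ refers to the limit $n\to\infty$ followed by $R\to0$.

By Corollary \ref{ckin}, $\int_{|t-t_n|\le\sigma}\K\lesssim\sigma$. So by \eqref{vir}, if $\zeta$ is a cutoff that vanishes near $X_n$, then $\|\zeta u(t)\|_{L^2}^2$ varies by $O(\sigma\|\nabla\zeta\|_{L^\infty})$ on $|t-t_n|\le\sigma$. Combine this with \eqref{lip} and Theorem \ref{tscale}. On compact sets away from the atoms, we get $u(t,y_n^i+\cdot)-\varphi_i=o(1)$ in $L^2$, uniformly for $|t-t_n|\le\sigma$. Since $\langle\K\rangle\lesssim1$, \eqref{sob} shows that the convergence also holds in $L^{2+p}$ on average. By lower semicontinuity of the kinetic energy,
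\begin{equation}\label{e1}
\langle E(\theta_1u)\rangle\ge\sum_iE(\theta_1\varphi_i)-o(1),
\end{equation}
where each $\theta_1$ is translated by $y_n^i$. Likewise, the average of the integral over $Z$ converges to the sum of the same integrals for the $\varphi_i$.

Next, by \eqref{stage}, balls of radius $K/4$ centered in the support of $\theta_2$ have small mass at time $t_n$, when $K$ and $n$ are large. So the concentric balls of radius $K/8$ have small mass for $|t-t_n|\le\sigma$. By \eqref{sob},
\begin{equation}\label{e2}
E(\theta_2u)\ge-CK^{-2}.
\end{equation}

Finally, apply Lemma \ref{lvir} to $v=\theta_0u$, which vanishes on $\{D\ge\Lambda\}$. By Corollary \ref{ckin}, $V(t_n)\lesssim R^4$ and $\kappa\sim L^2R^2$. Hence $w(\sigma^{-1}+h^{-2})\lesssim_LR^{1/2}$. Since $V\ge0$,
\begin{equation}\label{e0}
\langle E(\theta_0u)\rangle\ge-CL^{-2}-o(1).
\end{equation}

Average \eqref{split}, insert \eqref{e1}--\eqref{e0}, and let $n\to\infty$, $R\to0$, and $L\to\infty$. Then let $r\to0$ and $K\to\infty$. Since $\varphi_i\in H^1$, Hardy's inequality shows that $\theta_1\varphi_i\to\varphi_i$ in $H^1$, and that the integrals over $Z$ tend to zero. Thus $\sum E(\varphi_i)\le0$.
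\end{proof}

This completes the proof of Theorem \ref{tmain}.

\section{A global solution}\label{sglob}
\begin{proof}[Proof of Theorem \ref{tglob}]
Define $v$ on $[-1,0)$ by
\[
u(t,x)=t^{-d/2}e^{i|x|^2/4t}\,v\Big(-\frac1t,\frac xt\Big),\qquad t\ge1 .
\]
Since $u$ has finite variance, $v$ is an $H^1$ solution of \eqref{nls}, see \cite{Caz}. Let $v^*$ be its weak limit at time $0$. By the standard asymptotics of the free evolution, there exists $u_+\in L^2$ with
\[
t^{-d/2}e^{i|x|^2/4t}v^*(x/t)=e^{it\Delta}u_++o_{L^2}(1).
\]
If $v$ does not blow up at time $0$, the theorem holds with $J=0$.

Otherwise, apply Theorem \ref{tmain} to $v$ at the times $-1/t_n$. This gives scales $\tilde\lambda_{j,n}=o(t_n^{-1/2})$ and convergent centers $\tilde x_{j,n}$. Put $\lambda_{j,n}=t_n\tilde\lambda_{j,n}$ and $x_{j,n}=t_n\tilde x_{j,n}$, and write
\[
\frac{|x|^2}{4t_n}=\frac{x\cdot x_{j,n}}{2t_n}-\frac{|x_{j,n}|^2}{4t_n}+\frac{|x-x_{j,n}|^2}{4t_n}.
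\]
Since $\lambda_{j,n}^2=o(t_n)$, the last term changes the $j$-th bubble by $o(1)$ in $L^2$. This proves Theorem \ref{tglob}.
\end{proof}

\end{document}
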